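\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\E{{\mathbb E\,}}
\def\g{{\mathfrak g}}
\def\w{{\mathfrak w}}
\def\PPP{{\mathscr P}}
\def\<{\langle}
\def\>{\rangle}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title{A Kirszbraun theorem for $L_p$ spaces and bi-invariant groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1<q\le 2\le p<\infty$. We show that a $1$-Lipschitz map from a subset of $X$ to $L_q$ extends to all of $X$ with Lipschitz constant at most $\sqrt{(p-1)/(q-1)}$ when $X$ is

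(a) an $L_p$ space or the Schatten $p$-class,

(b) the $p$-Wasserstein space over a separable Hilbert space,

(c) a unitary group with the bi-invariant Schatten $p$-metric, or one of its biquotients.

For $X=L_p$ this proves a conjecture of Naor, Peres, Schramm and Sheffield, and for $p=q=2$ it is Kirszbraun's theorem. The extension takes values in the closed convex hull of the original image and respects the symmetries of the original map.

All three cases follow from one theorem on bi-invariant Lie groups. Its proof uses a tower in which each point is repeatedly replaced by a pair of points.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and the main result.}
Given metric spaces $X$ and $Y$, write $e(X,Y)$ for the infimum of those $c$ for which every Lipschitz map $f:A\to Y$, $A\subset X$, has an extension $F:X\to Y$ with $\Lip(F)\le c\Lip(f)$.

Kirszbraun \cite{Kir} proved that $e(L_2,L_2)=1$. For linear maps, Maurey \cite{Mau} extended operators from subspaces of type $2$ spaces into cotype $2$ spaces, losing only the product of the type and cotype constants. Ball \cite{Ball} introduced Markov type and cotype to obtain a nonlinear version, and proved that $e(L_2,L_q)<\infty$ for $1<q\le2$. Naor, Peres, Schramm and Sheffield \cite{NPSS} then proved that
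\begin{equation}\label{old}
e(L_p,L_q)\le 24\sqrt{\frac{p-1}{q-1}},\qquad 1<q\le 2\le p<\infty .
\end{equation}
They conjectured that the factor $24$ can be removed. The resulting bound would contain Kirszbraun's theorem, while (\ref{old}) does not even show that $e(L_p,L_q)\to1$ as $p,q\to2$. We prove this conjecture as a case of a theorem about groups.

A \textit{dyadic martingale} in a Banach space $E$ is a sum $M=\sum_{j=1}^n\epsilon_jd_j$, where $\epsilon_1,\dots,\epsilon_n$ are independent uniform signs and $d_j\in E$ is a function of $\epsilon_1,\dots,\epsilon_{j-1}$. Let $T(E)\in[0,\infty]$ be the least constant such that
\begin{equation}\label{mtype}
\E\|M\|^2\le T(E)^2\sum_{j=1}^n\E\|d_j\|^2
\end{equation}
for all dyadic martingales.

By a \textit{bi-invariant Lie group} we mean a connected Banach--Lie group $G$ whose Lie algebra $\g$ has an $\Ad$-invariant norm defining its topology. We give $G$ the corresponding length metric. Banach spaces are examples, and so are connected compact Lie groups with bi-invariant Riemannian or Finsler metrics. Affine isometries of $G$ are defined in Section \ref{Prelim}. They include left and right translations. For Banach spaces and for Riemannian metrics they include all surjective isometries.

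\begin{theorem}\label{MainThm}
Let $G$ be a bi-invariant Lie group with $T(\g)<\infty$, and let $Y$ be a reflexive Banach space with $T(Y^*)<\infty$. Every Lipschitz map $f:A\to Y$ on a nonempty set $A\subset G$ has an extension $F:G\to Y$ with the following properties.
\begin{enumerate}
\item\label{PLip} $\Lip(F)\le T(\g)\,T(Y^*)\Lip(f)$.
\item\label{PConv} $F(G)$ lies in the closed convex hull of $f(A)$.
\item\label{PSym} If $\sigma$ is an affine isometry of $G$ with $\sigma(A)=A$, and $\tau$ is a surjective isometry of $Y$ with $f\circ\sigma=\tau\circ f$ on $A$, then $F\circ\sigma=\tau\circ F$ on $G$.
\end{enumerate}
\end{theorem}

Reflexivity in fact follows from $T(Y^*)<\infty$, see \cite{Pis}. The main claim is (\ref{PLip}), where no numerical factor appears.

Let $S_p$ be the Schatten class. By \cite{BCL}, for $2\le p<\infty$ all $x,y$ in $L_p$ or in $S_p$ satisfy
$$\|x+y\|^2+\|x-y\|^2\le 2\|x\|^2+2(p-1)\|y\|^2 .$$
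Induction on $n$ in (\ref{mtype}) gives
\begin{equation}\label{TLp}
T(L_p)\le\sqrt{p-1},\qquad T(S_p)\le\sqrt{p-1}.
\end{equation}
The exponent $q'$ conjugate to $q$ satisfies $q'-1=1/(q-1)$. Hence Theorem \ref{MainThm} gives the conjecture, in the following form.

\begin{corollary}\label{CorLp}
Let $1<q\le2\le p<\infty$, let $X$ be $L_p$ or $S_p$, and let $C$ be a nonempty closed convex subset of $L_q$ or $S_q$. Then
$$e(X,C)\le\sqrt{\frac{p-1}{q-1}} .$$
\end{corollary}

The proof resembles a construction of Zolotov \cite{ZFlat}. Following an observation of Lytchak, he presents a bi-invariant group $G$ as a quotient of $\sqrt2G\times\sqrt2G$, iterates this to get a tower over $G$, and lifts measures up the tower without loss. In this way he obtains the exact Markov type constant of compact Lie groups. For a vector space the projections of this tower are, after a change of coordinates, the midpoint maps. A point of the $n$-th floor is then a dyadic martingale of length $n$.

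We use a tower of midpoint splittings over the group $G\times Y^*$, and we minimize over all lifts of a point. Bi-invariance lets us move a point together with its lift, so an upper bound on second differences passes through each floor with the same constant. A lower bound with that constant appears in the limit. The Nash embedding used in \cite{ZFlat} is not needed.

Several ingredients have earlier sources. Azagra, Le Gruyer and Mudarra \cite{AGM}, building on \cite{LG}, obtained the Kirszbraun extension between Hilbert spaces as a partial derivative of a $C^{1,1}$ function on their product, and we follow that idea. Lemma \ref{Insert} is a version for groups of Ilmanen's insertion lemma \cite{Ilm}. Insertion by envelopes in normed spaces appears in \cite{Kry} and \cite{AM}. The function in Lemma \ref{Gauge} comes from Pisier's renorming argument \cite{Pis}. For Hilbert spaces, extensions that respect a group of isometries were constructed in \cite{CSS}.

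\subsection{Question about the exact constant.}
We do not claim that Corollary \ref{CorLp} is an equality. The order $\sqrt p$ is known to be necessary. Indeed, a Lipschitz retraction onto a Hilbertian subspace yields a linear projection with no larger norm \cite{Lin}, and projections onto the Gaussian subspace of $L_p$ have norm at least a constant multiple of $\sqrt p$, see \cite{GLR}.

The dependence on $q$ is less clear. It was recently shown that $e(L_2,\ell_1)<\infty$, see \cite{OAI}. Theorem \ref{MainThm} does not cover that case.

\begin{Question}
What is the exact value of $e(L_p,L_2)$ for $2<p<\infty$?
\end{Question}

\subsection{Application to quotients and Wasserstein spaces.}

\begin{definition}
Let $\Gamma$ be a group of isometries of $G$. The \textit{quotient} $G/\Gamma$ is the set of orbits with the distance $\inf_{\sigma\in\Gamma}d(x,\sigma x')$, where orbits at distance zero are identified.
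\end{definition}

Lang and Schroeder \cite{LS} proved that $e(X,L_2)=1$ for Alexandrov spaces $X$ of non-negative curvature. For $p$-Wasserstein spaces over Euclidean spaces, extension theorems follow from the Markov type bounds of \cite{ZMT} and the generalization of Ball's theorem in \cite{MN}. That route loses numerical factors, which the next corollary avoids.

\begin{corollary}\label{CorQuot}
Let $G$ and $Y$ be as in Theorem \ref{MainThm}, and let $\Gamma$ be a group of affine isometries of $G$. Then $e(G/\Gamma,Y)\le T(\g)T(Y^*)$. In particular, for $1<q\le2\le p<\infty$ we have
$$e(X,L_q)\le\sqrt{\frac{p-1}{q-1}}$$
in each of the following cases.
\begin{enumerate}
\item\label{QW} $X=\PPP_p(H)$ is the $p$-Wasserstein space over a separable Hilbert space $H$.
\item\label{QU} $X=K_1\backslash U(N)/K_2$, where $K_1,K_2$ are closed subgroups and the metric on $U(N)$ comes from the Schatten $p$-norm.
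\item\label{QR} $p=2$, and $X$ is the quotient of a connected compact Lie group with a bi-invariant Riemannian metric by a group of isometries.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\pi:G\to G/\Gamma$ be the projection and let $f$ be a $1$-Lipschitz map from $B\subset G/\Gamma$ to $Y$. The map $f\circ\pi$ on $\pi^{-1}(B)$ is $1$-Lipschitz and $\Gamma$-invariant. By (\ref{PSym}) of Theorem \ref{MainThm}, its extension $F$ is $\Gamma$-invariant. So for every $\sigma\in\Gamma$,
$$\|F(x)-F(x')\|=\|F(x)-F(\sigma x')\|\le T(\g)T(Y^*)\,d(x,\sigma x').$$
Taking the infimum over $\sigma$ shows that $F$ descends to the required extension. Cases (\ref{QU}) and (\ref{QR}) now follow from (\ref{TLp}).

For (\ref{QW}) take $G=L_p([0,1];H)$, and let $\Gamma$ consist of the measure preserving automorphisms of $[0,1]$, acting by composition. Gaussian variables embed $H$ linearly and isometrically into $L_p$. Hence $G$ also embeds into an $L_p$ space, and $T(G)\le\sqrt{p-1}$.

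Every measure in $\PPP_p(H)$ is the law of an element of $G$. It remains to check that
$$W_p(\operatorname{law}x,\operatorname{law}x')=\inf_{\sigma\in\Gamma}\|x-x'\circ\sigma\|_p .$$
The inequality $\le$ is clear. If $x$ and $x'$ take finitely many values, every coupling of their laws is the law of some pair $(x,x'\circ\sigma)$: cut the level sets into pieces of the prescribed measures and match the pieces. Such functions are dense and both sides are continuous, so equality always holds.
\end{proof}

\section{Preliminaries and notation}\label{Prelim}

All Banach spaces are regarded as real. We write $\<z,y\>$ for the value of $z\in Y^*$ at $y\in Y$.

Let $G$ be a bi-invariant Lie group. For $\xi\in\g$ we write $e^\xi=\exp\xi$, and we call a curve $t\mapsto xe^{t\xi}$ a \textit{line}. In a Banach space, $xe^\xi$ means $x+\xi$.

A \textit{path} is a piecewise $C^1$ map $\gamma:[0,1]\to G$, and $\delta\gamma=\gamma^{-1}\dot\gamma\in\g$ is its left logarithmic derivative. The distance $d(x,x')$ is the infimum of $\int_0^1\|\delta\gamma\|\,dt$ over paths from $x$ to $x'$.

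The exponential map is a diffeomorphism near $0$. So on each $C^1$ piece of a path we have, uniformly in $t$,
$$\gamma(t)^{-1}\gamma(t+s)=\exp\big(s\,\delta\gamma(t)+o(s)\big).$$
Passing to Riemann sums, we see that broken lines suffice to compute the distance:
\begin{equation}\label{broken}
d(x,x')=\inf\Big\{\sum_{j=1}^n\|\xi_j\|:\ x'=xe^{\xi_1}\cdots e^{\xi_n}\Big\}.
\end{equation}
Running broken lines at constant speed and using the Cauchy--Schwarz inequality, we also get
\begin{equation}\label{energy}
d(x,x')^2=\inf_\gamma\int_0^1\|\delta\gamma\|^2\,dt .
\end{equation}

An \textit{affine isometry} of $G$ is a diffeomorphism $\sigma$ that preserves lengths of tangent vectors and takes parametrized lines to parametrized lines. For such a map
\begin{equation}\label{affine}
\sigma(xe^{t\xi})=\sigma(x)e^{tL_x\xi},\qquad \delta(\sigma\circ\gamma)=L_\gamma\,\delta\gamma,
\end{equation}
where each $L_x$ is a surjective linear isometry of $\g$. Translations are affine isometries. So are all surjective isometries of a Banach space, by the Mazur--Ulam theorem. The same holds for a bi-invariant Riemannian metric, since then the lines are the geodesics.

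For a function $\varphi$ on a Lie group $W$ with Lie algebra $\w$, put
$$\Delta_\omega\varphi(w)=\varphi(we^\omega)+\varphi(we^{-\omega})-2\varphi(w),\qquad \omega\in\w .$$
Let $Q:\w\to[0,\infty)$. We call $\varphi:W\to\R$ \textit{$Q$-concave} if $\Delta_\omega\varphi(w)\le Q(\omega)$ for all $w$ and $\omega$. We call it \textit{$Q$-convex} if $-\varphi$ is $Q$-concave. No continuity is assumed. The infimum of a family of $Q$-concave functions is $Q$-concave whenever it is finite everywhere.

\section{Proof of Theorem \ref{MainThm}}

We will build a function $\Phi$ on $G\times Y^*$ whose second differences are bounded on both sides, and define $F(x)$ as the derivative of $\Phi(x,\cdot)$ at $0$. The function $\Phi$ comes from the following lemma, which contains the tower construction.

\begin{lemma}\label{Insert}
Let $W$ be a Banach--Lie group and let $Q:\w\to[0,\infty)$ be $\Ad$-invariant, with $Q(0)=0$. Put
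$$R\varphi(w)=\inf_{\omega\in\w}\ \tfrac12\big(\varphi(we^\omega)+\varphi(we^{-\omega})+Q(\omega)\big).$$
Suppose that $\varphi^-\le\varphi^+$, where $\varphi^-$ is $Q$-convex and $\varphi^+$ is $Q$-concave. Then $R^n\varphi^+$ decreases pointwise to a function $\Phi$ such that
$$\varphi^-\le\Phi\le\varphi^+\quad\text{and}\quad|\Delta_\omega\Phi(w)|\le Q(\omega)\ \text{ for all }w,\omega .$$
\end{lemma}

The operator $R$ splits $w$ into a pair of points with midpoint $w$ and pays for the splitting. So $R^n$ minimizes over configurations of $2^n$ points above $w$, that is, over the $n$-th floor of the tower.

\begin{proof}
The operator $R$ is monotone, and the choice $\omega=0$ shows that $R\varphi\le\varphi$. Since $\varphi^-$ is $Q$-convex, $R\varphi^-=\varphi^-$. Thus $R^n\varphi^+$ is a decreasing sequence bounded below by $\varphi^-$. Let $\Phi$ be its limit.

We claim that if $\varphi$ is $Q$-concave and $R\varphi$ is finite, then $R\varphi$ is $Q$-concave. Fix $w\in W$ and $\eta\in\w$. Put $\zeta=\Ad_w\eta$, so that $we^{\pm\eta}=e^{\pm\zeta}w$. For every $v\in W$ we have $e^{\pm\zeta}v=ve^{\pm\Ad_{v^{-1}}\zeta}$. By the invariance of $Q$,
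\begin{equation}\label{left}
\varphi(e^\zeta v)+\varphi(e^{-\zeta}v)\le2\varphi(v)+Q(\eta).
\end{equation}
Take any $\omega\in\w$ and use it to split both $e^\zeta w$ and $e^{-\zeta}w$. Applying (\ref{left}) with $v=we^{\omega}$ and with $v=we^{-\omega}$, we get
\begin{align*}
R\varphi(e^\zeta w)+R\varphi(e^{-\zeta}w)
&\le\frac12\sum_{s,t\in\{-1,1\}}\varphi(e^{s\zeta}we^{t\omega})+Q(\omega)\\
&\le\varphi(we^\omega)+\varphi(we^{-\omega})+Q(\omega)+Q(\eta).
\end{align*}
The infimum of the last line over $\omega$ is $2R\varphi(w)+Q(\eta)$. This proves the claim. Hence every $R^n\varphi^+$ is $Q$-concave, and so is $\Phi$.

Finally, the definition of $R$ gives
$$2R^{n+1}\varphi^+(w)\le R^n\varphi^+(we^\omega)+R^n\varphi^+(we^{-\omega})+Q(\omega).$$
Letting $n\to\infty$ shows that $\Phi$ is $Q$-convex.
\end{proof}

The next two lemmas provide substitutes for squared distances whose second differences are bounded above.

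\begin{lemma}\label{Gauge}
Let $E$ be a Banach space with $T=T(E)<\infty$. There is a Borel function $u_E:E\to\R$, invariant under surjective linear isometries, such that
$$\|x\|^2\le u_E(x)\le T^2\|x\|^2,$$
$$u_E(x+h)+u_E(x-h)\le2u_E(x)+2T^2\|h\|^2$$
for all $x,h\in E$.
\end{lemma}

\begin{proof}
Put
$$u_E(x)=\sup\Big\{\E\|x+M\|^2-T^2\sum_j\E\|d_j\|^2\Big\},$$
where $M=\sum_j\epsilon_jd_j$ runs over all dyadic martingales. This function is invariant under surjective linear isometries. It is a supremum of continuous functions, hence Borel.

The choice $M=0$ gives the lower bound. If $\epsilon_0$ is an additional independent sign, then $\epsilon_0(x+M)$ is a dyadic martingale. Applying (\ref{mtype}) to it gives the upper bound.

Now let $M_+$ and $M_-$ be dyadic martingales, padded with zeros to the same length. Form the martingale whose first step is $\epsilon_0h$ and which continues as $M_+$ if $\epsilon_0=1$ and as $M_-$ if $\epsilon_0=-1$. Using it in the definition of $u_E(x)$ and taking the supremum over $M_\pm$, we obtain
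$$u_E(x)\ge\tfrac12\big(u_E(x+h)+u_E(x-h)\big)-T^2\|h\|^2.\qedhere$$
\end{proof}

\begin{lemma}\label{GroupGauge}
Let $G$ be a bi-invariant Lie group with $T=T(\g)<\infty$. There is a function $u:G\times G\to\R$ such that
$$d(a,x)^2\le u(a,x)\le T^2d(a,x)^2,$$
$$u(a,xe^\xi)+u(a,xe^{-\xi})\le2u(a,x)+2T^2\|\xi\|^2$$
for all $a,x\in G$ and $\xi\in\g$. Moreover, $u(\sigma a,\sigma x)=u(a,x)$ for every affine isometry $\sigma$.
\end{lemma}

\begin{proof}
Let $u(a,x)$ be the infimum of $\int_0^1u_\g(\delta\gamma)\,dt$ over paths from $a$ to $x$. The two-sided bound follows from (\ref{energy}) and Lemma \ref{Gauge}. The invariance follows from (\ref{affine}).

Given a path $\gamma$ from $a$ to $x$, put $\gamma_\pm(t)=\gamma(t)e^{\pm t\xi}$. These paths join $a$ to $xe^{\pm\xi}$, and
$$\delta\gamma_\pm(t)=\Ad_{e^{\mp t\xi}}\big(\delta\gamma(t)\pm\xi\big).$$
Since $u_\g$ is $\Ad$-invariant, Lemma \ref{Gauge} gives
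$$u_\g(\delta\gamma_+)+u_\g(\delta\gamma_-)\le2u_\g(\delta\gamma)+2T^2\|\xi\|^2.$$
Integrate and take the infimum over $\gamma$.
\end{proof}

We turn to the extension. A constant map extends by the same constant, so after rescaling we may assume that $\Lip(f)=1$. Write $T=T(\g)$, $T_*=T(Y^*)$ and $u_*=u_{Y^*}$. On the Lie algebra of $W=G\times Y^*$ consider the $\Ad$-invariant function
$$Q(\xi,k)=T^2\|\xi\|^2+T_*^2\|k\|^2 .$$
Let
$$h(k)=\sup_{a\in A}\<k,f(a)\>\in(-\infty,\infty],\qquad k\in Y^*,$$
be the support function of $f(A)$. It is subadditive and positively homogeneous, and $h(0)=0$.

\textit{Step 1: Construction of $\Phi$.} For $(x,z)\in W$ define
\begin{align*}
\varphi^+(x,z)&=\inf_{a\in A,\ k\in Y^*}\Big\{\<z-k,f(a)\>+h(k)+\tfrac12u(a,x)+\tfrac12u_*(z-k)\Big\},\\
\varphi^-(x,z)&=\sup_{b\in A}\Big\{\<z,f(b)\>-\tfrac12u(b,x)-\tfrac12u_*(z)\Big\}.
\end{align*}
The variable $k$ serves only to obtain property (\ref{PConv}).

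Let us check that $\varphi^-\le\varphi^+$. Fix $a,b,k$ and put $z'=z-k$. Since $h(k)\ge\frac12\<k,f(a)+f(b)\>$, we have
\begin{align*}
\<z,f(b)\>-\<z',f(a)\>-h(k)
&\le\tfrac12\<z+z',f(b)-f(a)\>\\
&\le\tfrac12\big(\|z\|+\|z'\|\big)\big(d(a,x)+d(b,x)\big)\\
&\le\tfrac12\big(\|z\|^2+\|z'\|^2+d(a,x)^2+d(b,x)^2\big)\\
&\le\tfrac12\big(u_*(z)+u_*(z')+u(a,x)+u(b,x)\big).
\end{align*}
This is the required inequality. The choice $k=0$ shows that $\varphi^+<\infty$, and clearly $\varphi^->-\infty$. So both functions are finite.

By Lemmas \ref{Gauge} and \ref{GroupGauge}, each expression under the infimum with $h(k)<\infty$ is a $Q$-concave function of $(x,z)$. Likewise each expression under the supremum is $Q$-convex. Hence $\varphi^+$ is $Q$-concave and $\varphi^-$ is $Q$-convex. Lemma \ref{Insert} gives a function $\Phi=\lim_nR^n\varphi^+$ between them with
\begin{equation}\label{twosided}
|\Delta_{(\xi,k)}\Phi(x,z)|\le T^2\|\xi\|^2+T_*^2\|k\|^2 .
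\end{equation}
For $x=a\in A$, use this same $a$ and $k=0$ in $\varphi^+$, and $b=a$ in $\varphi^-$. Since $u(a,a)=0$, we get
\begin{equation}\label{contact}
|\Phi(a,z)-\<z,f(a)\>|\le\tfrac12T_*^2\|z\|^2 .
\end{equation}

\textit{Step 2: Bounding the mixed differences.} Put
$$D(x,x';z,z')=\Phi(x',z')-\Phi(x',z)-\Phi(x,z')+\Phi(x,z).$$
We claim that
\begin{equation}\label{mixed}
|D(x,x';0,z)|\le TT_*\,d(x,x')\,\|z\| .
\end{equation}
Expanding the definitions gives
$$D(xe^{-\xi},xe^{\xi};z-k,z+k)=\Delta_{(\xi,k)}\Phi(x,z)-\Delta_{(\xi,-k)}\Phi(x,z).$$
By (\ref{twosided}), the absolute value of this quantity is at most $2Q(\xi,k)$.

Now cut the line from $x$ to $xe^\xi$ into $m$ equal parts, and the segment from $0$ to $z$ into $n$ equal parts. The quantity $D$ is additive under such subdivisions. Each of the $mn$ small rectangles has half-sides $\xi/(2m)$ and $z/(2n)$. Therefore
$$|D(x,xe^\xi;0,z)|\le2mn\,Q\Big(\frac{\xi}{2m},\frac z{2n}\Big)
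=\frac12\Big(\frac nmT^2\|\xi\|^2+\frac mnT_*^2\|z\|^2\Big).$$
The infimum of the right-hand side over positive integers $m,n$ is $TT_*\|\xi\|\|z\|$. Summing along a broken line from $x$ to $x'$ and using (\ref{broken}), we obtain (\ref{mixed}).

\textit{Step 3: Construction of $F$ and proof of (\ref{PLip}).} Fix $x\in G$ and put $\psi(z)=\Phi(x,z)-\Phi(x,0)$. By (\ref{twosided}) with $\xi=0$,
\begin{equation}\label{jensen}
\Big|\psi(z)+\psi(z')-2\psi\Big(\frac{z+z'}2\Big)\Big|\le\frac{T_*^2}4\|z-z'\|^2 .
\end{equation}
Apply this to the pair $2^{-n}z$ and $0$. It shows that the terms with indices $n$ and $n+1$ of the sequence $2^n\psi(2^{-n}z)$ differ by at most $2^{-n-2}T_*^2\|z\|^2$. So the limit
$$\ell_x(z)=\lim_{n\to\infty}2^n\big(\Phi(x,2^{-n}z)-\Phi(x,0)\big)$$
exists, and $\ell_x(z)=2\ell_x(z/2)$. Applying (\ref{jensen}) to $2^{-n}z$ and $2^{-n}z'$ and passing to the limit, we get $\ell_x(z)+\ell_x(z')=\ell_x(z+z')$.

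By (\ref{contact}) we have $\ell_a(z)=\<z,f(a)\>$ for $a\in A$. By (\ref{mixed}) we have
$$|\ell_x(z)-\ell_{x'}(z)|\le TT_*\,d(x,x')\,\|z\| .$$
Taking $x'\in A$ shows that $|\ell_x(z)|\le c_x\|z\|$ for some constant $c_x$. An additive function with such a bound is a continuous linear functional. Since $Y$ is reflexive, $\ell_x(z)=\<z,F(x)\>$ for a unique $F(x)\in Y$. The two facts just noted say that $F$ extends $f$ and that $\Lip(F)\le TT_*$.

\textit{Step 4: Proof of (\ref{PConv}).} Let $l\in Y^*$ with $h(l)<\infty$. Replacing $k$ by $k+l$ in the definition of $\varphi^+$ and using the subadditivity of $h$, we get
$$\varphi^+(x,z+l)\le\varphi^+(x,z)+h(l).$$
The operator $R$ is monotone and commutes with translations in $z$ and with adding constants. So the same inequality holds for every $R^n\varphi^+$, and hence for $\Phi$.

Use it with $z=0$ and with $2^{-n}l$ in place of $l$. In the limit we get $\<l,F(x)\>\le h(l)$. By the Hahn--Banach theorem, $F(x)$ lies in the closed convex hull of $f(A)$.

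\textit{Step 5: Proof of (\ref{PSym}).} By the Mazur--Ulam theorem, $\tau(y)=Ly+c$ for a surjective linear isometry $L$ and some $c\in Y$. Since $\tau$ maps $f(A)$ onto itself,
$$h(k)=h(L^*k)+\<k,c\>.$$
Substitute $\sigma a$ for $a$ in the definition of $\varphi^+(\sigma x,z)$. The invariance of $u$ and $u_*$ gives
$$\varphi^+(\sigma x,z)=\varphi^+(x,L^*z)+\<z,c\>.$$
By (\ref{affine}), the operator $R$ commutes with the substitution $x\mapsto\sigma x$. It also commutes with the substitution $z\mapsto L^*z$ and with adding the linear function $\<z,c\>$. So the same identity holds for every $R^n\varphi^+$, and hence for $\Phi$. By the definition of $F$,
$$\<z,F(\sigma x)\>=\<L^*z,F(x)\>+\<z,c\>\qquad\text{for all }z\in Y^*.$$
Thus $F(\sigma x)=\tau(F(x))$. \qed

\end{document}
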